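\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{\large\bf A Lee--Yang Theorem for Gap Probabilities in $\beta$ Ensembles
with Arbitrary Weight}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The number of eigenvalues in an interval, or in the complement of an interval,
is shown to be a sum of independent Bernoulli variables for every $\beta$
ensemble on the line or the circle. No restriction is placed on $\beta>0$, on
the dimension $N$ or on the weight. The generating function of the gap
probabilities therefore has the determinant form familiar from $\beta=2$. This
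follows from a theorem of Lee--Yang type: the average of
$\prod_j e^{i\theta(x_j)}$ cannot vanish when the total variation of $\theta$
around the (projective) circle is less than $2\pi$. The constant $2\pi$ is
optimal, and for $\beta>2$ the Bernoulli property can fail on a union of two
arcs. Consequences include a determinant for the joint counts in three
intervals, real and interlacing zeros for the average characteristic
polynomials, and central and local limit theorems whose only hypothesis is that
the variance diverges. Analogous results are obtained for one dimensional gases
with convex repulsion, and for integer valued height functions on arbitrary
graphs.
\end{abstract}
\medskip
\noindent
AMS classification - primary: 60B20, secondary: 26C10, 60G55, 82B20

\section{Introduction}

The exact theory of eigenvalue free regions rests on a determinant. For a
matrix ensemble with unitary symmetry, the probabilities $E(k;I)$ that a set
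$I$ holds exactly $k$ eigenvalues have the generating function
\begin{equation}
 \sum_{k}(1-\xi)^kE(k;I)=\det(1-\xi K_I)=\prod_j(1-\xi p_j),
 \qquad 0\le p_j\le 1 ,
\label{det}
\end{equation}
where $K_I$ is the Christoffel--Darboux operator restricted to $I$. The
Painlev\'e evaluations of Jimbo, Miwa, M\^ori and Sato \cite{JMMS} and of Tracy
and Widom \cite{TW} start from this formula. So do those of Witte, Forrester and
Cosgrove \cite{WFC}, who treated an interval $(-s,s)$ and the double interval
complementary to it. The product in (\ref{det}) also has a probabilistic
meaning: the number $n(I)$ of eigenvalues in $I$ is distributed as a sum of
independent Bernoulli variables \cite{HKPV}. This explains the central limit
theorems of Costin and Lebowitz \cite{CL} and Soshnikov \cite{So}, and gives the
local limit theorem of Forrester and Lebowitz \cite{FL}.

Our objective is to show that (\ref{det}) does not depend on unitary symmetry.
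The $\beta$ ensemble with weight $\mu$ is the probability measure proportional
to
\begin{equation}
 \prod_{1\le j<k\le N}|x_k-x_j|^{\beta}\,\prod_{l=1}^N d\mu(x_l).
\label{pdf}
\end{equation}
Here $\beta>0$, and $\mu$ is any finite Borel measure on the real line or the
unit circle for which (\ref{pdf}) has finite, nonzero mass. Averages are written
$\langle\,\cdot\,\rangle$. We think of the line as closed up at infinity, so that
an \emph{arc} of the line is an interval or the complement of one. All the sets
considered in \cite{WFC} are then arcs, or meet the support of the weight in the
same set as an arc does. For a real function $\theta$ put
\begin{equation}
 V(\theta)=\sup\sum_{j=1}^{n}|\theta(y_{j+1})-\theta(y_j)|,
 \qquad y_{n+1}=y_1,
\label{var}
\end{equation}
the supremum being over all finite sequences $y_1,\dots,y_n$ in cyclic order.
Our main result (Proposition \ref{P-main}) is that, for all $\beta$, $N$ and
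$\mu$,
\begin{equation}
 V(\theta)<2\pi\quad\Longrightarrow\quad
 \Big\langle\prod_{j=1}^Ne^{i\theta(x_j)}\Big\rangle\neq0 .
\label{main}
\end{equation}
Since $V(\gamma\one_I)\le2|\gamma|$ for an arc $I$, and since positive factors
can be absorbed in $\mu$, it follows that (\ref{det}) holds for every arc, with
a symmetric matrix $0\le K_I\le1$. The central and local limit theorems just
mentioned thereby extend to all $\beta$ ensembles, the first of them for every
linear statistic of bounded variation.

Earlier results of this type rely on a determinant or a Pfaffian. For $\beta=2$
the set $I$ is arbitrary, and the process is strongly Rayleigh in the sense of
Borcea, Br\"and\'en and Liggett \cite{BBL}. For $\beta=1$ the same follows from
Purbhoo's theorem on totally nonnegative Pl\"ucker coordinates \cite{Pu}.
Pfaffian ensembles are also studied in \cite{Ka,FL}. For $\beta\le2$ the theory
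of Lorentzian polynomials \cite{ALOV,BH} gives log-concavity, a weaker property
than real zeros. For general $\beta$, Gaussian fluctuations of counts have been
proved for the circular ensemble \cite{Ki}, for the ${\rm Sine}_\beta$ process
\cite{KVV} and for analytic one-cut potentials \cite{BMP}, and Fisher--Hartwig
asymptotics for the circular ensemble are taken up in \cite{CMNN}. Those results
are asymptotic, and each uses the particular weight. We know of no earlier proof
of real zeros outside the classical values of $\beta$.

The model for (\ref{main}) is the theorem of Lee and Yang \cite{LY}. Our proof
removes sites one or two at a time while controlling ratios of partition
functions, an idea found in Heilmann and Lieb \cite{HL} and in Chudnovsky and
Seymour \cite{CS}. It also uses a form of Bochner's tube theorem
\cite[\S2.5]{Ho}, which we prove directly. The only property required of the
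interaction is a four point inequality, the multiplicative form of a condition
of Kalmanson \cite{Kal}.

Two limitations should be stated. The matrix $K_I$ is shown to exist, but we
have no formula for it. Also, while we show that (\ref{det}) can fail for a
union of two arcs when $\beta>2$, we have not decided whether it holds for all
sets $I$ when $\beta<2$, $\beta\ne1$.

In Section 2 the theorem is proved for a lattice gas on a circle. Section 3
passes to the $\beta$ ensembles and gives the determinant formulas, their
optimality, and the result on characteristic polynomials. Section 4 treats
fluctuations and the bulk and edge limits. In Section 5 convex gases and height
functions are reduced to the lattice gas of Section 2.

\section{The General Formalism}

Consider $n$ sites $1,\dots,n$ in cyclic order. An arc is a set of cyclically
consecutive sites. For $\theta\in\R^n$ we write
$V(\theta)=\sum_j|\theta_{j+1}-\theta_j|$ with $\theta_{n+1}=\theta_1$, in
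agreement with (\ref{var}). Note that
\begin{equation}
 V(\theta)=2(\max\theta-\min\theta)
\label{range}
\end{equation}
if $\theta$ is constant on each of three arcs which partition the sites. The
same is true if $\theta$ becomes monotone, from a suitable starting point, when
one site adjacent to that starting point is removed.

\begin{definition}
Positive numbers $a_{ij}=a_{ji}$, $i\ne j$, form an admissible interaction if
\begin{equation}
 a_{ik}\,a_{jl}\ \ge\ a_{ij}\,a_{kl}
\label{K}
\end{equation}
whenever $i,j,k,l$ are distinct sites in cyclic order, with any one of them
listed first.
\end{definition}

The restriction of an admissible interaction to a subset of the sites is again
admissible.

\begin{definition}
For $0\le N\le n$ and $f\in\mathbb{C}^n$ the partition function is
\begin{equation}
 Z_N(f)=\sum_{|S|=N}\ \prod_{\{i,j\}\subset S}a_{ij}\ \prod_{j\in S}f_j ,
\label{Z}
\end{equation}
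where $S$ runs over sets of sites.
\end{definition}

We first show that it is enough to consider phases which are carried by a single
arc.

\begin{proposition}\label{P-convex}
Suppose that $Z_N(f)\ne0$ whenever $f_j=w_je^{i\gamma\one_J(j)}$, with all
$w_j>0$, $J$ an arc and $0\le\gamma<\pi$. Then $Z_N(f)\ne0$ whenever
$f_j=w_je^{i\theta_j}$ with all $w_j>0$ and $V(\theta)<2\pi$.
\end{proposition}
Proof - As $Z_N$ is homogeneous we may take $\min\theta=0$. Splitting each level
set $\{\theta>t\}$, $t\ge0$, into its maximal arcs gives a finite sum
\[
 \theta=\sum_\alpha c_\alpha\one_{J_\alpha},\qquad c_\alpha>0,\qquad
 \sum_\alpha c_\alpha=\tfrac12V(\theta)<\pi .
\]
Because of the last inequality there are smooth functions $b_\alpha$ on the
circle $|z|=1$, with disjoint supports and values in $[0,\pi)$, such that
$b_\alpha$ has mean $c_\alpha$. Let $g_\alpha$ be analytic in the unit disc and
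continuous on its closure, with $\im g_\alpha=b_\alpha$ on the boundary and
$g_\alpha(0)=ic_\alpha$. For $0\le t\le1$ let $H_t(z)$ be the value of $Z_N$ at
\[
 f_j=w_j\exp\Big(t\sum_\alpha g_\alpha(z)\one_{J_\alpha}(j)\Big).
\]
At each point of $|z|=1$ at most one $b_\alpha$ is nonzero, so $H_t(z)\neq0$
there by hypothesis. By the argument principle the number of zeros of $H_t$ in
the disc is independent of $t$. It is zero, since $H_0$ is a positive constant.
In particular $H_1(0)\ne0$, which is the assertion.
$\square$

\begin{proposition}\label{P-lattice}
Let the interaction be admissible and $0\le N\le n$. If $f_j=w_je^{i\theta_j}$
with all $w_j>0$ and $V(\theta)<2\pi$, then $Z_N(f)\ne0$.
\end{proposition}
Proof - We use induction on $n$, assuming the statement for all smaller numbers
of sites, all particle numbers and all positive moduli. By Proposition
\ref{P-convex} and a cyclic relabelling we may suppose that
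\[
 f_j=w_j\quad(j\le m),\qquad f_j=w_je^{i\gamma}\quad(j>m),
\]
where $1\le m<n$ and $0\le\gamma<\pi$. If $N\in\{0,1,n-1,n\}$, the terms of
(\ref{Z}) have at most two distinct arguments, differing by $\gamma$, and cannot
sum to zero. This covers $n\le3$, and leaves $2\le N\le n-2$.

Let $M=\{2,\dots,n-1\}$. For a positive function $g$ on $M$ and $0\le k\le n-2$,
let $Y_k(g)$ be the $k$ particle partition function on $M$ with weights
$f_jg_j$. By the induction hypothesis $Y_k(g)\neq0$. We write $\Phi(Y_k(g))$ for
the branch of its argument which is continuous in $(g,\gamma)$ and vanishes at
$\gamma=0$. Denote by $a_1$ and $a_n$ the functions $j\mapsto a_{1j}$ and
$j\mapsto a_{nj}$ on $M$. Separating the terms of (\ref{Z}) according to the
occupation of the sites $1$ and $n$ gives
\begin{equation}
 Z_N(f)=C+f_1A_1+f_nA_n+a_{1n}f_1f_nB ,
\label{four}
\end{equation}
where
\[
 C=Y_N(1),\qquad A_1=Y_{N-1}(a_1),\qquad A_n=Y_{N-1}(a_n),\qquad
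 B=Y_{N-2}(a_1a_n).
\]
We will show that the four terms of (\ref{four}) lie in a sector of opening at
most $\gamma$. This requires two comparisons of arguments.

\medskip\noindent
\emph{Adding a particle.} For $r\in\{1,n\}$ and $1\le k\le n-2$ we claim that
\begin{equation}
 0\le\Phi(Y_k(g))-\Phi(Y_{k-1}(ga_r))\le\gamma .
\label{add}
\end{equation}
Indeed $Y_k(g)+cY_{k-1}(ga_r)$ is a partition function on the $n-1$ sites
$M\cup\{r\}$, with weight $c$ at $r$. The phases are nondecreasing along $M$ and
lie in $[0,\gamma]$, and $r$ sits between the last and the first site of $M$. By
(\ref{range}) the total variation is less than $2\pi$ for all $c\ne0$ with
$\gamma-\pi<\arg c<\pi$, so for such $c$ the partition function is nonzero.
Hence the argument of $Y_k(g)/Y_{k-1}(ga_r)$ lies in $[0,\gamma]+2\pi\Z$. The
difference in (\ref{add}) is continuous in $\gamma\in[0,\pi)$ and vanishes at
$\gamma=0$, and (\ref{add}) follows.

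\medskip\noindent
\emph{Tilting the weight.} If $\tilde g/g$ is nondecreasing on $M$, we claim that
\begin{equation}
 \Phi(Y_k(\tilde g))\ge\Phi(Y_k(g)).
\label{tilt}
\end{equation}
A positive nondecreasing function is a constant times a product of step
functions $s^{\one(j>t)}$ with $s\ge1$. It therefore suffices to show that the
argument of the polynomial
\[
 q(s)=Y_k\big(g\,s^{\one(j>t)}\big)
\]
is nondecreasing for $s>0$. Take $s$ complex, with $\arg s=-\delta$ and
$0\le\delta<\pi$. The phases along $M$ are then constant on three consecutive
blocks, some of which may be empty. Their values are $0,\gamma,\gamma-\delta$ if
$t\ge m$, and $0,-\delta,\gamma-\delta$ if $t<m$. In both cases (\ref{range})
gives $V\le2\max(\gamma,\delta)<2\pi$, so $q(s)\ne0$. Thus every zero $\rho$ of
$q$ has $\im\rho\ge0$, and none is positive. For $s>0$ we conclude that
\[
 \frac{d}{ds}\arg q(s)=\sum_\rho\frac{\im\rho}{|s-\rho|^2}\ge0 ,
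\]
which proves (\ref{tilt}).

\medskip\noindent
\emph{Conclusion.} For $j<k$ in $M$, the inequality (\ref{K}) for the sites
$1,j,k,n$ reads $a_{1k}/a_{nk}\ge a_{1j}/a_{nj}$. So (\ref{tilt}) gives
$\Phi(A_1)\ge\Phi(A_n)$. Together with (\ref{add}), applied to the pairs
$(A_n,B)$, $(A_1,B)$, $(C,A_1)$ and $(C,A_n)$, this yields
\begin{gather*}
 \Phi(B)\le\Phi(A_n)\le\Phi(A_1)\le\Phi(B)+\gamma,\\
 \Phi(A_1)\le\Phi(C)\le\Phi(A_n)+\gamma .
\end{gather*}
The four terms of (\ref{four}) are nonzero and have the arguments $\Phi(C)$,
$\Phi(A_1)$, $\Phi(A_n)+\gamma$ and $\Phi(B)+\gamma$. All of these lie in the
interval $[\Phi(A_1),\Phi(A_n)+\gamma]$, whose length is at most $\gamma<\pi$.
Their sum is therefore nonzero.
$\square$

\section{The $\beta$ Ensembles}

For four points in cyclic order on a line or a circle, Ptolemy's identity states
that
\[
 |y_i-y_k||y_j-y_l|=|y_i-y_j||y_k-y_l|+|y_i-y_l||y_j-y_k| .
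\]
Consequently $a_{ij}=|y_i-y_j|^\beta$ is admissible for every $\beta>0$.

\subsection{Zero-Free Region}

\begin{proposition}\label{P-main}
Consider the ensemble (\ref{pdf}). If $\theta$ is real with $V(\theta)<2\pi$, and
$w$ is a bounded positive Borel function, then
\[
 \Big\langle\prod_{j=1}^Nw(x_j)e^{i\theta(x_j)}\Big\rangle\ne0 .
\]
\end{proposition}
Proof - Absorb $w$ in $\mu$, and normalise $\mu$ to have unit mass. The function
$\theta$ is bounded and Borel, so
\[
 F(s)=\int\prod_{j<k}|x_k-x_j|^\beta\prod_{l=1}^Ne^{s\theta(x_l)}d\mu(x_l)
\]
is entire, and $F(0)>0$. Let $F_n$ be the same integral with $\mu$ replaced by
the empirical measure of $n$ independent samples from $\mu$. Terms with a
repeated sample vanish, so the strong law for $U$-statistics \cite{Hoe} applies.
It shows that almost surely $F_n(s)\to F(s)$ for $s=0$ and for all $s$ in a
countable dense set. We have $|F_n(s)|\le e^{N|s|\sup|\theta|}F_n(0)$, and so the
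convergence is locally uniform.

For large $n$ there are at least $N$ distinct sample points, because $F_n(0)>0$.
Then $F_n(s)$ is $N!$ times a partition function (\ref{Z}) on those points, with
phases $\theta\im s$. By Proposition \ref{P-lattice} it has no zeros in the strip
$|\im s|V(\theta)<2\pi$. By Hurwitz's theorem neither has $F$, and the strip
contains $s=i$.
$\square$

\subsection{Determinant Formulas}

\begin{proposition}\label{P-det}
Consider the ensemble (\ref{pdf}).

(a) For every arc $I$ there are numbers $1\ge p_1(I)\ge\dots\ge p_N(I)\ge0$ such
that
\begin{equation}
 \sum_{k=0}^N(1-\xi)^kE(k;I)=\prod_{j=1}^N\big(1-\xi p_j(I)\big).
\label{bern}
\end{equation}
That is, $n(I)$ is distributed as a sum of independent Bernoulli variables with
these parameters.

(b) For every partition of the line or circle into three arcs $I_1,I_2,I_3$ there
are real symmetric positive semidefinite $N\times N$ matrices with
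$K_1+K_2+K_3=1$ and
\begin{equation}
 \big\langle z_1^{n(I_1)}z_2^{n(I_2)}z_3^{n(I_3)}\big\rangle
 =\det(z_1K_1+z_2K_2+z_3K_3).
\label{three}
\end{equation}

(c) If $I\subset I'$ are arcs then $p_j(I)\le p_j(I')$ for all $j$.
\end{proposition}
Proof - By Proposition \ref{P-main} the polynomial $\langle z^{n(I)}\rangle$ is
nonzero for $z\ne0$, $|\arg z|<\pi$. Its zeros thus lie in $(-\infty,0]$. As it
equals $1$ at $z=1$, it is a product of $N$ factors $1-p_j+p_jz$ with
$0\le p_j\le1$. This is (a).

Denote the left side of (\ref{three}) by $P(z)$. It is homogeneous of degree $N$
and $P(e)=1$, where $e=(1,1,1)$. If $z_1,z_2,z_3$ lie in the same open half
plane bounded by $\R$, then (\ref{range}) and Proposition \ref{P-main} give
$P(z)\ne0$. So $t\mapsto P(x+te)$ has only real zeros for every $x\in\R^3$. By
the theorem of Helton and Vinnikov \cite{HV,LPR}, a real homogeneous polynomial
of degree $N$ in three variables with this property and with $P(e)=1$ is of the
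form (\ref{three}), with real symmetric $K_r$ summing to the identity. On the open
positive orthant $P>0$, so $\sum z_rK_r$ is nonsingular there. It is positive
definite at $e$, hence throughout the orthant, and therefore each $K_r$ is
positive semidefinite. This is (b).

For (c) we may enlarge $I$ at one end at a time, and so take $I=I_1$,
$I'=I_1\cup I_2$. By (\ref{three}) the $p_j(I)$ and $p_j(I')$ are the ordered
eigenvalues of $K_1$ and $K_1+K_2$, and the min-max principle applies.
$\square$

\medskip
For the double interval $I=(-\infty,a)\cup(b,\infty)$, formula (\ref{three}) gives
\[
 \big\langle(1-\xi_1)^{n((-\infty,a))}(1-\xi_2)^{n((b,\infty))}\big\rangle
 =\det(1-\xi_1K_1-\xi_2K_2)
\]
for every $\beta$ and every weight. The choice $\xi_1=\xi_2=1$, $-a=b=s$ is the
distribution function of the spectral radius, which was evaluated in \cite{WFC}
for the Gaussian and symmetric Jacobi weights at $\beta=2$.

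\subsection{Special Cases}

Two examples show that the hypotheses above cannot be relaxed.

\begin{proposition}\label{P-sharp}
For no $\beta>0$ can the condition $V(\theta)<2\pi$ in Proposition \ref{P-main} be
replaced by $V(\theta)\le2\pi$. For each $\beta>2$ there is an ensemble with
$N=2$, and a union $I$ of two arcs, for which $\langle z^{n(I)}\rangle$ has
nonreal zeros.
\end{proposition}
Proof - Let $I$ be an arc for which $n(I)$ is not almost surely constant. By
(\ref{bern}) the polynomial $\langle z^{n(I)}\rangle$ has a zero $-r<0$. Then the
average in Proposition \ref{P-main} vanishes for $w=r^{\one_I}$ and
$\theta=\pi\one_I$, and $V(\theta)=2\pi$.

For the second statement put equal masses at $\pm1,\pm i$, and let $I$ consist of
two short arcs about $\pm1$. Then $\langle z^{n(I)}\rangle$ is proportional to
\[
 2^\beta z^2+4\cdot2^{\beta/2}z+2^\beta ,
\]
whose discriminant $4\cdot2^\beta(4-2^\beta)$ is negative exactly when $\beta>2$.
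$\square$

\medskip
The nonreal zeros persist when the four masses are smoothed, and a M\"obius map
carries the example to the line. The value $\beta=2$ is also where the truncated
pair correlation of ${\rm Sine}_\beta$ changes from being negative at large
distances to being oscillatory \cite{As}. This suggests that (\ref{bern}) holds
for all Borel sets when $\beta\le2$, but our proof does not reach that statement.

\subsection{Average Characteristic Polynomials}

Let $\mu$ be a measure on the line with all moments finite, and set
\[
 \pi_N(z)=\Big\langle\prod_{j=1}^N(z-x_j)\Big\rangle,\qquad \pi_0=1.
\]
For $\beta=2$ these are, by Heine's formula, the monic orthogonal polynomials of
$\mu$. For other $\beta$ there is in general no orthogonality, but the basic facts
about the zeros remain true.

\begin{proposition}\label{P-char}
For every $\beta>0$ the zeros of $\pi_N$ are real, and those of $\pi_{N-1}$
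interlace them, with coincidences permitted.
\end{proposition}
Proof - Suppose first that $\mu$ has masses $w_j$ at $y_1<\dots<y_n$, $n\ge N$. Fix
$z$ with $\im z>0$ and put $f_j=w_j(z-y_j)$. The arguments of the $f_j$ increase
with $j$ and lie in $(0,\pi)$. Hence $Z_N(f)$ and $Z_{N-1}(f)$, which are positive
multiples of $\pi_N(z)$ and $\pi_{N-1}(z)$, are nonzero.

Now add a site $n+1$ with $a_{j,n+1}=1$ for all $j$. The interaction remains
admissible, since $a_{ik}\ge\max(a_{ij},a_{jk})$ for $i<j<k\le n$. Give the new site
a weight $c\ne0$ with $0\le\arg c\le\pi$. By (\ref{range}) the phases still have
$V<2\pi$, so $Z_N(f)+cZ_{N-1}(f)\ne0$. It follows that
\[
 \im\frac{\pi_N(z)}{\pi_{N-1}(z)}>0\qquad(\im z>0),
\]
which for real rooted polynomials implies interlacing.

For general $\mu$ use the empirical measures from the proof of Proposition
\ref{P-main}. The coefficients of the monic polynomials $\pi_N$ and $\pi_{N-1}$
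converge, and both properties pass to the limit.
$\square$

\section{Fluctuations and Scaling Limits}

\subsection{Limit Theorems}

The constants in the next result are absolute. They do not depend on $\beta$, $N$,
$\mu$, the arc or the test function.

\begin{proposition}\label{P-clt}
Consider the ensemble (\ref{pdf}).

(a) Let $I$ be an arc, and let $X=n(I)$ have mean $m$ and variance $\sigma^2>0$.
Then
\begin{equation}
 \sup_{k\in\Z}\Big|\sigma\Pr(X=k)-\frac{1}{\sqrt{2\pi}}
 e^{-(k-m)^2/2\sigma^2}\Big|\le\frac{C}{\sigma},
\label{lclt}
\end{equation}
and for $t>0$
\begin{equation}
 \Pr(|X-m|\ge t)\le2\exp\Big(-\frac{t^2}{2\sigma^2+2t/3}\Big).
\label{conc}
\end{equation}

(b) Let $g$ be real with $V(g)<\infty$, and let $X=\sum_jg(x_j)$ have mean $m$ and
variance $\sigma^2>0$. Then
\begin{equation}
 \sup_{t\in\R}\Big|\Pr(X\le m+\sigma t)-
 \frac1{\sqrt{2\pi}}\int_{-\infty}^te^{-u^2/2}du\Big|\le\frac{C\,V(g)}{\sigma}.
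\label{be}
\end{equation}
\end{proposition}
Proof - The estimates (\ref{lclt}) and (\ref{conc}) hold for every sum of
independent Bernoulli variables. The first is the local limit theorem recalled in
\cite{Pi}, and the second is Bernstein's inequality. So (a) follows from
Proposition \ref{P-det}.

For (b) we use a theorem of Michelen and Sahasrabudhe \cite{MS}. It states that if
a bounded integer valued variable has variance $\sigma^2$, and its generating
function has no zeros $z\neq0$ with $|\arg z|<\delta$, then the left side of
(\ref{be}) is at most $C/(\delta\sigma)$. For integer valued $g$, Proposition
\ref{P-main} allows $\delta=2\pi/V(g)$, and (\ref{be}) follows.

In general write $g=g_1-g_2$, where $g_1,g_2$ are nondecreasing on the line, or on
the circle cut at a point, and each has oscillation at most $V(g)$. The integer
valued function $g^{(q)}=\lfloor qg_1\rfloor-\lfloor qg_2\rfloor$ satisfies
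$V(g^{(q)})\le4qV(g)+4$, and $g^{(q)}/q\to g$ uniformly. Apply (\ref{be}) to
$g^{(q)}$ and let $q\to\infty$.
$\square$

\medskip
Thus along any sequence of ensembles a count with divergent variance obeys the
local limit theorem. Likewise a linear statistic with $V(g)/\sigma\to0$ is
asymptotically normal. The weights may be discrete, singular or supported on many
intervals, and $\beta$ may vary with $N$.

\subsection{Bulk and Edge Scaling}

\begin{proposition}\label{P-limit}
Let $X$ be the limit in distribution of counts $X_N=n(I_N)$ in arcs $I_N$, for any
sequence of ensembles (\ref{pdf}). Then
\begin{equation}
 \big\langle(1-\xi)^X\big\rangle=e^{-c\xi}\prod_{j\ge1}(1-\xi p_j),
\label{limit}
\end{equation}
where $c\ge0$, $0\le p_j\le1$ and $\sum p_j<\infty$. Moreover (\ref{lclt}) and
(\ref{conc}) hold for $X$, if its variance is positive.
\end{proposition}
Proof - By (\ref{bern}) the variance of $X_N$ is at most its mean
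$m_N=\sum_jp_j(I_N)$. Tightness and Chebyshev's inequality then force $m_N$ to be
bounded. Pass to a subsequence on which $m_N\to m$ and $p_j(I_N)\to p_j$ for each
$j$, and put $c=m-\sum p_j\geq0$. Since $p_j(I_N)\le m_N/j$, the products
(\ref{bern}) converge locally uniformly to the right side of (\ref{limit}). In
particular the means and variances converge, and the two estimates pass to the
limit.
$\square$

\medskip
The proposition applies to the ${\rm Sine}_\beta$ process on a bounded interval
\cite{VV}. It also applies to the ${\rm Airy}_\beta$ process on $(s,\infty)$
\cite{RRV}, where the value of (\ref{limit}) at $\xi=1$ is the Tracy--Widom
distribution function of index $\beta$.

For ${\rm Sine}_\beta$ more can be said. A factor $e^{-c\xi}$ with $c>0$ would make
$\Pr(X\ge k)$ at least as large as a Poisson tail. But
$\log\Pr(X\ge k)\sim-\frac{\beta}{2}k^2\log k$ by \cite{HoV}, and so $c=0$. Hence for
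every $\beta$ the bulk generating function is the Fredholm determinant of a positive
trace class contraction. The variance diverges with the length of the interval, by
the central limit theorem of \cite{KVV}, so (\ref{lclt}) gives the local limit
theorem for this process.

\section{Reductions of Other Models to the Lattice Gas}

The logarithmic interaction entered only through (\ref{K}). We close with two further
classes of models to which Proposition \ref{P-lattice} applies.

\subsection{Gases with Convex Repulsion}

\begin{proposition}\label{P-gas}
Let $U:(0,\infty)\to[0,\infty)$ be convex and nonincreasing, and let $\mu$ be a finite
nonatomic measure on $\R$. Then all zeros of the grand partition function
\[
 \Xi(z)=\sum_{k\ge0}\frac{z^k}{k!}\int
 \exp\Big(-\sum_{i<j}U(|x_i-x_j|)\Big)\,d\mu(x_1)\cdots d\mu(x_k)
\]
are real and negative.
\end{proposition}
Proof - Take sites $y_1<\dots<y_n$ with $U_{ij}=U(|y_i-y_j|)$ and weights $zw_j$,
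$w_j>0$. Follow them by $2N$ reservoir sites of weight $1$, and put $U_{ij}=0$ for every
pair that contains a reservoir site. The interaction $a_{ij}=e^{-U_{ij}}$ is admissible.
Indeed for four original sites $i<j<k<l$ we have $U_{ik}+U_{jl}\le U_{ij}+U_{kl}$ by
monotonicity, and $U_{ik}+U_{jl}\le U_{jk}+U_{il}$ by convexity. With exactly one
reservoir site (\ref{K}) follows from monotonicity, and with more it follows from
$U\ge0$.

By Proposition \ref{P-lattice}, $Z_N\ne0$ for $z\notin(-\infty,0]$. A set of $k$ original
sites appears in $Z_N$ with the factor $\binom{2N}{N-k}$. So $Z_N/\binom{2N}{N}$ converges,
as $N\to\infty$, to the grand partition function on $y_1,\dots,y_n$. Now let the $y_j$ be
independent samples from the normalised measure $\mu$, with $w_j=\mu(\R)/n$. The
coefficients converge to those of $\Xi$ by \cite{Hoe}, and are dominated by those of
$e^{\mu(\R)z}$. Hurwitz's theorem, applied to both limits, completes the proof.
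$\square$

\subsection{Height Functions}

Let $G$ be a finite connected graph with vertices $0,1,\dots,m$ and oriented edges
$e=(e^-,e^+)$. Consider functions $h$ from the vertices to $\Z$, with $h_0=0$, and with
probability proportional to
\begin{equation}
 \prod_eW_e(h_{e^+}-h_{e^-}).
\label{height}
\end{equation}
We allow each $W_e\geq0$ to be of either of two types. The first is Gaussian,
$W(k)=e^{-ck^2+bk}$ with $c>0$ and $b\in\R$. The second has finite support, and all nonzero
roots of $\sum_kW(k)z^k$ are negative. The total mass of (\ref{height}) is assumed
positive. For log-concave $W_e$ it is known that $h_u-h_v$ has a log-concave law
\cite{Sh}. For the present class we obtain real zeros.

\begin{proposition}\label{P-height}
If $\xi_v\in\R$, $\sum_v\xi_v=0$ and $\sum_v|\xi_v|<2\pi$, then
\[
 \Big\langle\exp\Big(i\sum_v\xi_vh_v\Big)\Big\rangle\ne0 .
\]
For any two vertices, all nonzero zeros of $\langle z^{h_u-h_v}\rangle$ are negative, and
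$X=h_u-h_v$ satisfies (\ref{lclt}) and (\ref{conc}) if its variance is positive.
\end{proposition}
Proof - Suppose first that all edges are Gaussian, so that (\ref{height}) reads
\begin{equation}
 \exp\Big(-\sum_{u<v}c_{uv}(h_v-h_u)^2+\sum_vb_vh_v\Big),\qquad c_{uv}\ge0 .
\label{gauss}
\end{equation}
Arrange blocks $B_1,\dots,B_{m+1}$ of $2L$ sites each around a circle. To a set $S$ of
$N=(m+1)L$ sites assign the heights
\[
 h_v=|S\cap(B_1\cup\dots\cup B_v)|-vL ,
\]
so that $h_0=h_{m+1}=0$. Up to a constant, $h_v-h_u$ is the number of particles in the arc
$J_{uv}=B_{u+1}\cup\dots\cup B_v$. Expanding the squares, (\ref{gauss}) becomes a constant
times the summand of (\ref{Z}), with positive $f_j$ and
\[
 a_{ij}=\exp\Big(-2\sum_{u<v}c_{uv}\one(i,j\in J_{uv})\Big).
\]
This is admissible. For if $i,j,k,l$ are in cyclic order, an arc containing $i$ and $k$
contains $j$ or $l$, and an arc containing $j$ and $l$ contains $i$ or $k$. Hence for every
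arc $J$
\[
 \one(i,k\in J)+\one(j,l\in J)\le\one(i,j\in J)+\one(k,l\in J).
\]

Next, $\sum_v\xi_vh_v$ differs by a constant from $\sum_{j\in S}\theta_j$, where
$\theta=\sum_{u=v}^m\xi_u$ on $B_v$. For this choice $V(\theta)=\sum_v|\xi_v|$. So by
Proposition \ref{P-lattice} the lattice average of $\exp(s\sum\xi_vh_v)$ has no zeros in the
strip $|\im s|\sum|\xi_v|<2\pi$. As in Proposition \ref{P-det}, $h_u-h_v$ is then a shifted
sum of independent Bernoulli variables.

A given $h$ arises from $\prod_{v=1}^{m+1}\binom{2L}{L+h_v-h_{v-1}}$ sets $S$. After division
by $\binom{2L}{L}^{m+1}$ this number is at most $1$, and it tends to $1$ as $L\to\infty$.
Since $G$ is connected, dominated convergence shows that the laws of $h$ converge to
(\ref{gauss}), with all exponential moments. By Hurwitz's theorem the strip remains free of
zeros, and (\ref{lclt}) and (\ref{conc}) pass to the limit.

A weight of the second type is a constant times a convolution of a point mass at some $k_0$
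with weights $t^k\one(k\in\{0,1\})$, $t>0$. Subdividing the edge, we may assume that it is one
of these factors. They are the decreasing limits, as $c\to\infty$, of the Gaussian weights
$e^{-c(k-k_0)^2}$ and $t^ke^{-ck(k-1)}$. The same passage to the limit therefore applies.
Finally, the statement about $\langle z^{h_u-h_v}\rangle$ follows on taking $z=e^s$, $\xi_u=1$,
$\xi_v=-1$ and all other $\xi$ equal to zero, for which the strip is $|\im s|<\pi$.
$\square$

\medskip
Proposition \ref{P-height} covers the integer valued Gaussian free field on any finite graph,
at any temperature. After an affine change of the heights on each parity class, it also covers
uniformly random homomorphisms from a bipartite graph to $\Z$. Fixed boundary heights are
imposed by point masses. In these models too, a local central limit theorem holds along every
sequence of graphs on which the variance diverges.

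\begin{thebibliography}{99}
\small
\bibitem{ALOV} N. Anari, K. Liu, S. Oveis Gharan and C. Vinzant, Log-concave polynomials II:
high-dimensional walks and an FPRAS for counting bases of a matroid, Ann. of Math. 199 (2024).
\bibitem{As} T. Assiotis, BKT transition for ${\rm Sine}_\beta$, arXiv:2610.13484.
\bibitem{BBL} J. Borcea, P. Br\"and\'en and T.M. Liggett, Negative dependence and the geometry of
polynomials, J. Amer. Math. Soc. 22 (2009).
\bibitem{BMP} P. Bourgade, K. Mody and M. Pain, Optimal local law and central limit theorem for
$\beta$-ensembles, Commun. Math. Phys. 390 (2022).
\bibitem{BH} P. Br\"and\'en and J. Huh, Lorentzian polynomials, Ann. of Math. 192 (2020).
\bibitem{CMNN} R. Chhaibi, P.-L. M\'eliot, J. Najnudel and A. Nikeghbali, Fisher--Hartwig
asymptotics and critical moments for the circular beta ensemble, arXiv:2611.02205.
\bibitem{CS} M. Chudnovsky and P. Seymour, The roots of the independence polynomial of a clawfree
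graph, J. Combin. Theory Ser. B 97 (2007).
\bibitem{CL} O. Costin and J.L. Lebowitz, Gaussian fluctuation in random matrices, Phys. Rev.
Lett. 75 (1995).
\bibitem{FL} P.J. Forrester and J.L. Lebowitz, Local central limit theorem for determinantal point
processes, J. Stat. Phys. 157 (2014).
\bibitem{HL} O.J. Heilmann and E.H. Lieb, Theory of monomer-dimer systems, Commun. Math. Phys. 25
(1972).
\bibitem{HV} J.W. Helton and V. Vinnikov, Linear matrix inequality representation of sets, Comm.
Pure Appl. Math. 60 (2007).
\bibitem{Hoe} W. Hoeffding, The strong law of large numbers for $U$-statistics, Institute of
Statistics Mimeo Series 302, University of North Carolina (1961).
\bibitem{HoV} D. Holcomb and B. Valk\'o, Overcrowding asymptotics for the ${\rm Sine}_\beta$
process, Ann. Inst. H. Poincar\'e Probab. Statist. 53 (2017).
\bibitem{Ho} L. H\"ormander, An Introduction to Complex Analysis in Several Variables, 3rd ed.,
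North-Holland, 1990.
\bibitem{HKPV} J.B. Hough, M. Krishnapur, Y. Peres and B. Vir\'ag, Determinantal processes and
independence, Probab. Surveys 3 (2006).
\bibitem{JMMS} M. Jimbo, T. Miwa, Y. M\^ori and M. Sato, Density matrix of an impenetrable Bose gas
and the fifth Painlev\'e transcendent, Physica D 1 (1980).
\bibitem{Kal} K. Kalmanson, Edgeconvex circuits and the traveling salesman problem, Canad. J.
Math. 27 (1975).
\bibitem{Ka} V. Kargin, On Pfaffian random point fields, J. Stat. Phys. 154 (2014).
\bibitem{Ki} R. Killip, Gaussian fluctuations for $\beta$ ensembles, Int. Math. Res. Not. (2008).
\bibitem{KVV} E. Kritchevski, B. Valk\'o and B. Vir\'ag, The scaling limit of the critical
one-dimensional random Schr\"odinger operator, Commun. Math. Phys. 314 (2012).
\bibitem{LY} T.D. Lee and C.N. Yang, Statistical theory of equations of state and phase
transitions II, Phys. Rev. 87 (1952).
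\bibitem{LPR} A.S. Lewis, P.A. Parrilo and M.V. Ramana, The Lax conjecture is true, Proc. Amer.
Math. Soc. 133 (2005).
\bibitem{MS} M. Michelen and J. Sahasrabudhe, Central limit theorems and the geometry of
polynomials, arXiv:1908.09020.
\bibitem{Pi} J. Pitman, Probabilistic bounds on the coefficients of polynomials with only real
zeros, J. Combin. Theory Ser. A 77 (1997).
\bibitem{Pu} K. Purbhoo, Total nonnegativity and stable polynomials, Canad. Math. Bull. 61 (2018).
\bibitem{RRV} J. Ram\'{\i}rez, B. Rider and B. Vir\'ag, Beta ensembles, stochastic Airy spectrum,
and a diffusion, J. Amer. Math. Soc. 24 (2011).
\bibitem{Sh} S. Sheffield, Random Surfaces, Ast\'erisque 304 (2005).
\bibitem{So} A. Soshnikov, Gaussian limit for determinantal random point fields, Ann. Probab. 30
(2002).
\bibitem{TW} C.A. Tracy and H. Widom, Fredholm determinants, differential equations and matrix
models, Commun. Math. Phys. 163 (1994).
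\bibitem{VV} B. Valk\'o and B. Vir\'ag, Continuum limits of random matrices and the Brownian
carousel, Invent. Math. 177 (2009).
\bibitem{WFC} N.S. Witte, P.J. Forrester and C.M. Cosgrove, Gap probabilities for edge intervals in
finite Gaussian and Jacobi unitary matrix ensembles, Nonlinearity 13 (2000), arXiv:math-ph/0008032.
\end{thebibliography}

\end{document}
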